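\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage[margin=3cm]{geometry}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{PROP}[THM]{Proposition}
\theoremstyle{definition}
\newtheorem*{REM}{Remark}
\newcommand{\rw}{\mathbf{rw}}
\newcommand{\tw}{\mathbf{tw}}
\newcommand{\mmw}{\mathbf{mmw}}
\newcommand{\rank}{\mathbf{rank}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title{Rank-width of Graphs of Large Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lower bounds on rank-width that come from expansion lose a power of the degree. We determine whether this loss is real for graphs that look locally like trees. We show that
(i) for every large $d$ and every $g$, some $d$-regular graph of girth greater than $g$ on $n$ vertices has tree-width at least $(1-\delta)n$, although its whole adjacency matrix has binary rank at most $\delta n$, where $\delta=d^{-1/200}$, and
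(ii) in $G(n,p)$ with $p\le\frac12$ and in random regular graphs, asymptotically almost surely, the rank of every cut is within $o(n)$ of its matching number.
As corollaries, the best exponent in a bound on tree-width by a power of rank-width at girth $g$ is $1+\Theta(1/g)$, and binary linear codes beat routing in undirected networks by an unbounded factor.
\end{abstract}

\section{Introduction}

The \emph{rank-width} $\rw(G)$ of Oum and Seymour~\cite{OS} measures how well a graph $G$ can be decomposed along cuts of small rank over $\F_2$. If each cut is measured by the largest matching across it instead, we obtain the \emph{maximum matching width} $\mmw(G)$. Both are defined in Section~2. The second parameter is close to the tree-width $\tw(G)$: by Vatshelle~\cite{Vat} (see also~\cite{JST}), every graph with an edge satisfies
\begin{equation}\label{eq:widths}
\rw(G)\le\mmw(G)\le\tw(G)+1\le3\,\mmw(G).
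\end{equation}

Lee, Lee and Oum~\cite{LLO} proved that for $c>1$ the random graph $G(n,c/n)$ has linear rank-width asymptotically almost surely (a.a.s.), that is, with probability tending to~$1$. They use an expander to find many edges in each balanced cut, and then pass from edges to rank at the cost of a power of the degree. Do, Erde and Kang~\cite{DEK} later treated the weakly supercritical range, and Cam, Gavoille, Le Borgne and Martiel~\cite{CGLM} obtained the bound $\Omega(n/d)$ for $d$-regular Ramanujan graphs.

Such bounds become weaker as the degree grows, whereas the rank-width of $G(n,c/n)$ approaches $n/3$ as $c\to\infty$~\cite{LLO}. The obvious way to make a sparse matrix degenerate is to fill it with small blocks of low rank, and this creates many short cycles. One might therefore expect that expansion and the absence of short cycles together force the rank-width of a random graph. Our main result says that they do not force even a fixed fraction of it.

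\begin{THM}\label{main}
There is $d_0$ such that for all integers $d\ge d_0$ and $g\ge3$, there is a $d$-regular graph $G$ of girth greater than $g$ on $n\le d^{20g}$ vertices with the following properties, where $\delta=d^{-1/200}$:
\begin{enumerate}[(i)]
\setlength{\itemsep}{1pt}
\item every two disjoint sets of at least $\delta n$ vertices are joined by an edge,
\item $\tw(G)\ge(1-\delta)n$, and
\item the adjacency matrix of $G$ has rank at most $\delta n$ over $\F_2$, and so $\rw(G)\le\delta n$.
\end{enumerate}
\end{THM}

Note that $d$ and $\delta$ stay fixed while $g\to\infty$. Apart from the exponent, the dependence on $d$ is best possible. Indeed, a column basis of a matrix meets every non-zero row, so $\mmw(G)\le d\cdot\rw(G)$ if $G$ has maximum degree $d$. There is no analogue over the reals, where $d$-regular graphs of growing girth have rank $n-o(n)$; see~\cite{ATV}.

Theorem~\ref{main} is derived from an explicit construction.

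\begin{THM}\label{explicit}
Let $d\ge64$ and $g\ge2$, and let $q$ be the least power of $4$ with $q\ge d$. There is an explicit $d$-regular bipartite graph of girth greater than $2g$, with $m=dq^{8g+3}$ vertices on each side, whose biadjacency matrix has rank at most $8d^{-1/55}m$ over $\F_2$.
\end{THM}

Such graphs were known for small girth. The classical projective planes and symplectic quadrangles of even order give examples of girth $6$ and $8$; see~\cite{SS}. Low-rank matrices with non-zero diagonal supported on graphs without triangles, or without short odd cycles, were constructed in~\cite{GH,BSY,HX}. Codes on coset geometries with Reed--Solomon local constraints are studied in~\cite{DLZ,KT,LTC}. As far as we know, none of these constructions gives small rank together with arbitrarily large girth.

Our second result shows that in random graphs there is no loss at all.

\begin{THM}\label{random}
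Let $G$ be $G(n,p)$ with $p=p(n)\le\frac12$, or a uniformly random $d$-regular graph on $n$ vertices with $d\ge3$ fixed. Then a.a.s.
\begin{enumerate}[(i)]
\setlength{\itemsep}{1pt}
\item simultaneously for all cuts, the rank and the matching number differ by $o(n)$,
\item $\rw(G)=\mmw(G)-o(n)\ge\frac13\tw(G)-o(n)$, and
\item in the regular case, $\rw(G)\ge\frac n3-\frac{2n}{\sqrt d}-o(n)$.
\end{enumerate}
\end{THM}

The rank of a single sparse random matrix is well understood~\cite{CEGHR,GKSS,HMZ}. The point of (i) is that it holds for exponentially many submatrices at once. It reduces the rank-width of $G(n,c/n)$ to a problem about matchings, but we do not compute the resulting value.

Fomin, Oum and Thilikos~\cite{FOT} showed that tree-width is at most polynomial in rank-width when a fixed complete bipartite subgraph is excluded. Theorem~\ref{main} determines how the exponent behaves when short cycles are excluded. In particular, no girth condition gives a linear bound.

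\begin{COR}
For $g\ge4$, let $\beta(g)$ be the infimum of all $\beta$ such that $\tw(G)=O(\rw(G)^\beta)$ for graphs $G$ of girth greater than $g$. Then
\[
1+\frac1{4000g}\le\beta(g)\le1+\frac1{\lfloor g/2\rfloor-1}.
\]
\end{COR}
\begin{proof}
Let $d\to\infty$ in Theorem~\ref{main}. We obtain arbitrarily large graphs with $\tw(G)\ge n/2$ and $\rw(G)\le n^{1-1/(4000g)}$, which gives the lower bound.

Let $h=\lfloor g/2\rfloor$. By the Moore bound, an $m$-vertex graph of girth greater than $2h$ has at most $2m^{1+1/h}$ edges. So the vertices of a matching of size $\nu$ across a cut span at most $8\nu^{1+1/h}$ edges. By Tur\'an's theorem, the matching contains an induced matching of size at least $\nu^{1-1/h}/17$, and the rank of the cut is at least this large. Hence $\mmw(G)\le(17\,\rw(G))^{h/(h-1)}$, and \eqref{eq:widths} gives the upper bound.
\end{proof}

A consequence for network coding is given in Corollary~\ref{coding}. We have not optimized any of the exponents.

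\section{Preliminaries}

Graphs are finite and simple unless we call them multigraphs. For disjoint sets $V_1,V_2\subseteq V(G)$, let $N_{V_1,V_2}$ be the submatrix of the adjacency matrix with rows $V_1$ and columns $V_2$. We write $\rho(V_1,V_2)$ for its rank over $\F_2$, and $\nu(V_1,V_2)$ for the largest size of a matching between $V_1$ and $V_2$. Expanding a non-zero minor shows that $\rho\le\nu$.

Consider a tree whose inner nodes have degree $3$ and whose leaves are the vertices of $G$. Each edge of the tree splits $V(G)$ into two parts. The \emph{rank-width} of $G$ is the least $k$ such that, for some such tree, $\rho\le k$ on all these splits. The \emph{maximum matching width} is defined in the same way with $\nu$ in place of $\rho$.

We bound tree-width from below by the following standard lemma.

\begin{LEM}\label{holes}
Let $G$ have $n$ vertices and let $t>0$. If every two disjoint sets of at least $t$ vertices are joined by an edge, then $\tw(G)+1>n-3t$.
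\end{LEM}
\begin{proof}
Take a tree-decomposition. For an edge of the tree, the vertices outside the intersection of its two bags form two sides with no edge between them. One side has fewer than $t$ vertices, and we orient the tree edge away from it. Let $X$ be the bag of a sink. Every component of $G-X$ has fewer than $t$ vertices. Suppose that $n-|X|\ge3t$. A minimal union of components with at least $t$ vertices has fewer than $2t$ vertices. The other components then contain more than $t$ vertices, contrary to the hypothesis.
\end{proof}

\section{Rank of algebraic graphs of large girth}

In this section we prove Theorem~\ref{explicit}. We define a geometry of points and lines without short cycles, and find many functions on the points that sum to zero on every line. There are as many lines as points, so counting equations gives no such function. We obtain them as coefficients of power series.

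Fix integers $s\ge3$ and $g\ge2$, and let $r=2^s$, $q=r^2$ and $K=\F_q$. All rings in this section have characteristic $2$. For a matrix $X$ and a power $k$ of $2$, let $X^{(k)}$ be obtained by raising each entry to the $k$-th power. This operation respects sums and products. For scalars and matrices over $K$ we write $\overline X=X^{(r)}$.

For $\lambda\in K$, let
\[
a_\lambda=\begin{pmatrix}1\\ \overline\lambda\end{pmatrix},\qquad
b_\lambda=\begin{pmatrix}\lambda&1\end{pmatrix},\qquad
E_\lambda=a_\lambda b_\lambda=\begin{pmatrix}\lambda&1\\ \lambda\overline\lambda&\overline\lambda\end{pmatrix}.
\]
Then
\begin{equation}\label{eq:E}
b_\lambda\overline{a_\mu}=\lambda+\mu,\qquad\text{and in particular}\qquad E_\lambda\overline{E_\lambda}=0.
\end{equation}
Fix $\omega\in K\setminus\F_r$, and let $Z_0$ be the $2\times4$ matrix $(I\mid\omega I)$. Its columns form a basis of $K^2$ over $\F_r$.

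A \emph{point} is a tuple $P=(Y,Z_1,\dots,Z_g)$ with $Y\in K^{2\times2}$ and $Z_j\in K^{2\times4}$. We call $Y$ the \emph{base} of $P$. Let $\Omega$ be the set of all $q^{8g+4}$ points. For $\lambda,x\in K$, define
\[
\sigma_\lambda(x)P=\bigl(Y+xE_\lambda,\ Z_1+xE_\lambda\overline{Z_0},\ \dots,\ Z_g+xE_\lambda\overline{Z_{g-1}}\bigr).
\]
By \eqref{eq:E}, this map does not change the matrices $E_\lambda\overline{Z_j}$. Hence $\sigma_\lambda(x)\sigma_\lambda(x')=\sigma_\lambda(x+x')$. The orbits of this action of $K$ are the \emph{lines of direction $\lambda$}. On each line the entry $Y_{12}$ takes every value exactly once, and each point lies on one line of each direction. So the incidence graph $\Gamma$ of points and lines is a $q$-regular bipartite graph.

\begin{LEM}\label{girth}
The girth of $\Gamma$ is greater than $2g$.
\end{LEM}
\begin{proof}
A cycle of length $2\ell$ gives a point $P$ fixed by $\sigma_{\lambda_\ell}(x_\ell)\cdots\sigma_{\lambda_1}(x_1)$, where all $x_i\ne0$ and $\lambda_i\ne\lambda_{i+1}$. Let $\theta_i$ be the $\F_r$-linear map $v\mapsto x_iE_{\lambda_i}\overline v$ on $K^2$, applied to matrices column by column. Then $\sigma_{\lambda_i}(x_i)$ acts on $\sum_{j=0}^gZ_jt^j$ as $1+t\theta_i$ modulo $t^{g+1}$. Write
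\[
(1+t\theta_\ell)\cdots(1+t\theta_1)=1+t\Theta_1+\dots+t^\ell\Theta_\ell .
\]
The image of $\theta_1$ is $Ka_{\lambda_1}$, and \eqref{eq:E} gives
\[
\theta_{i+1}(ca_{\lambda_i})=x_{i+1}\overline c\,(\lambda_{i+1}+\lambda_i)\,a_{\lambda_{i+1}}\qquad(c\in K).
\]
Thus $\Theta_\ell=\theta_\ell\cdots\theta_1\ne0$. Let $j\ge1$ be least with $\Theta_j\ne0$. If $\ell\le g$, then $j\le g$ and our product adds $\Theta_j(Z_0)$ to $Z_j$. This matrix is non-zero, because the columns of $Z_0$ span $K^2$ over $\F_r$. So $P$ is not fixed, a contradiction.
\end{proof}

Every point is a solution of the system
\begin{equation}\label{eq:tower}
Z_j^{(q)}+Z_j=\bigl(Y^{(q)}+Y\bigr)Z_{j-1}^{(r)}\qquad(1\le j\le g),
\end{equation}
since both sides vanish. We now study its solutions in formal power series. If $b$ is a power series without constant term, then the equation $w^q+w=b$ has exactly one solution without constant term, namely
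\begin{equation}\label{eq:AS}
w=b+b^q+b^{q^2}+\cdots.
\end{equation}
Let $P$ be a point with base $Y$, and let $\xi$ be a $2\times2$ matrix of power series over $K$ without constant terms. Applying \eqref{eq:AS} for $j=1,\dots,g$ in turn, we see that \eqref{eq:tower} has a unique solution with first component $Y+\xi$ and constant term $P$. We denote it by $P\langle\xi\rangle$. By uniqueness, it is obtained by substitution from the case where the entries of $\xi$ are four independent variables.

The next lemma says that these solutions fit together along each line, with a bound on degrees that does not depend on $g$. Let $\eta$ be the $2\times2$ matrix with $\eta_{12}=0$ whose other three entries are variables. We work in the ring $K[x][[\eta]]$ of power series in these three variables whose coefficients are polynomials in $x$. Give $x$ weight $1$ and each of the three variables weight $-(2r+2)$. A series has \emph{weight at most $k$} if each of its monomials does. Such bounds add under multiplication.

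\begin{LEM}\label{tube}
For each point $P$ and each $\lambda\in K$, there is a tuple $T(x,\eta)$ of matrices over $K[x][[\eta]]$ such that
\begin{enumerate}[(i)]
\item every entry of $T$ has weight at most $1$, and
\item $T(x_0+z,\eta)=\bigl(\sigma_\lambda(x_0)P\bigr)\langle zE_\lambda+\eta\rangle$ over $K[[z,\eta]]$ for every $x_0\in K$.
\end{enumerate}
\end{LEM}
\begin{proof}
Write $P=(Y,Z_1,\dots,Z_g)$ and $E=E_\lambda$. Let $L_0=Z_0$ and $L_j=Z_j+xE\overline{Z_{j-1}}$ for $j\ge1$. Since $E\overline E=0$, we have
\[
L_j^{(q)}+L_j=(x^q+x)E\overline{Z_{j-1}}=(x^q+x)EL_{j-1}^{(r)}.
\]
Therefore $T=(Y+xE+\eta,\,L_1+W_1,\dots,L_g+W_g)$ solves \eqref{eq:tower} if and only if
\begin{equation}\label{eq:W}
W_j^{(q)}+W_j=(x^q+x)EW_{j-1}^{(r)}+\bigl(\eta^{(q)}+\eta\bigr)\bigl(L_{j-1}^{(r)}+W_{j-1}^{(r)}\bigr)
\end{equation}
for $1\le j\le g$, where $W_0=0$.

We construct $W_j$ by induction so that its entries vanish at $\eta=0$ and have weight at most $-(r+2)$. Suppose that $W_{j-1}$ has these properties. Then the right side of \eqref{eq:W} vanishes at $\eta=0$. Its first term has weight at most
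\[
q-r(r+2)=-2r\le-(r+2),
\]
and its second term has weight at most $-(2r+2)+r=-(r+2)$. Define $W_j$ by \eqref{eq:AS}. Taking $q$-th powers preserves a negative upper bound on the weight, so $W_j$ is as required. This proves (i).

The tuple $T(x_0+z,\eta)$ solves \eqref{eq:tower} over $K[[z,\eta]]$. Its constant term is $\sigma_\lambda(x_0)P$, and its first component is $(Y+x_0E)+(zE+\eta)$. So (ii) follows from uniqueness.
\end{proof}

A function $\varphi:\Omega\to K$ has \emph{line degree at most $D$} if, for all $P$ and $\lambda$, the function $x\mapsto\varphi(\sigma_\lambda(x)P)$ on $K$ is given by a polynomial of degree at most $D$. The following proposition is the main step. Recall that a line has $r^2$ points.

\begin{PROP}\label{extend}
For each point $P_0$ there is a function $\varphi_{P_0}:\Omega\to K$ of line degree at most $6r+9$ that equals $1$ at $P_0$ and vanishes at all other points with the same base.
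\end{PROP}
\begin{proof}
Let $Y^0$ be the base of $P_0$. Choose a polynomial $F_0$ in the $8g+4$ coordinates that equals $1$ at $P_0$ and $0$ at all other points. Let $Q>\deg F_0$ be a power of $q$, and put
\[
F=F_0\cdot\prod_{i,j\in\{1,2\}}(Y_{ij}+Y^0_{ij})^{Q-1}.
\]
Then $\deg F\le5(Q-1)$. For a power series $h$ in four variables, let $\tau(h)$ be the coefficient of the monomial in which all four exponents equal $Q-1$. With $\xi$ a matrix of four variables, define
\[
\varphi_{P_0}(P)=\tau\bigl(F(P\langle\xi\rangle)\bigr).
\]
If $P$ has base $Y^0$, then $F(P\langle\xi\rangle)=F_0(P\langle\xi\rangle)\prod\xi_{ij}^{Q-1}$, and so $\varphi_{P_0}(P)=F_0(P)$. It remains to bound the line degree.

First, $\tau$ is unchanged by the substitution $\xi=zE_\lambda+\eta$. It suffices to check this on monomials in $\xi$. A monomial with an exponent at least $Q$ is sent into the ideal generated by the $Q$-th powers of the new variables, because taking $Q$-th powers is additive. A monomial of degree less than $4(Q-1)$ keeps its degree. In both cases $\tau$ is zero before and after the substitution. The only other monomial is $\prod\xi_{ij}^{Q-1}$. Since $\xi_{12}=z$, its image is congruent to $(z\eta_{11}\eta_{21}\eta_{22})^{Q-1}$ modulo $z^Q$, and $\tau$ remains $1$.

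Now fix $P$ and $\lambda$, and take $T$ from Lemma~\ref{tube}. Let $f(x)=\sum_if_ix^i$ be the coefficient of $(\eta_{11}\eta_{21}\eta_{22})^{Q-1}$ in $F(T(x,\eta))$. By Lemma~\ref{tube}(i), this series has weight at most $\deg F$. Hence
\begin{equation}\label{eq:degf}
\deg f\le5(Q-1)+3(2r+2)(Q-1)=(6r+11)(Q-1).
\end{equation}
By Lemma~\ref{tube}(ii) and the invariance of $\tau$, the value $\varphi_{P_0}(\sigma_\lambda(x_0)P)$ is the coefficient of $z^{Q-1}$ in $f(x_0+z)$. For $x_0\in K$ and $0\le b<Q$ we have $x_0^Q=x_0$, and therefore
\[
(x_0+z)^{aQ+b}\equiv x_0^a(x_0+z)^b\pmod{z^Q}.
\]
It follows that
\[
\varphi_{P_0}(\sigma_\lambda(x_0)P)=\sum_{a\ge0}f_{aQ+Q-1}\,x_0^a.
\]
By \eqref{eq:degf}, a non-zero term satisfies $aQ\le(6r+10)(Q-1)$, and so $a\le6r+9$.
\end{proof}

\begin{REM}
The graph $\Gamma$ resembles those of Lazebnik and Ustimenko~\cite{LU}, with a Frobenius twist, and \eqref{eq:tower} is an Artin--Schreier tower in the spirit of Garcia and Stichtenoth~\cite{GS}. The lines were suggested by Moret-Bailly's families of supersingular abelian varieties~\cite{MB}. The functional $\tau$ comes from the Cartier operator. Its contraction of degrees is familiar from Christol's theorem~\cite{Chr}, and its use to prescribe values of sections appears in~\cite{MS}.
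\end{REM}

Proposition~\ref{extend} controls one base at a time. To control almost all bases at once, we multiply by functions of the base. The next lemma is a form of the theorem of Guo, Kopparty and Sudan~\cite{GKS} that lifted Reed--Solomon codes have rate close to~$1$, and we use their method of binary digits.

\begin{LEM}\label{lifted}
There is a space $\mathcal H$ of functions $K^{2\times2}\to K$, of dimension at least $(1-2q^{-1/55})q^4$, such that
\[
\sum_{x\in K}h(Y+xE)\,x^j=0
\]
for all $h\in\mathcal H$, all $Y,E\in K^{2\times2}$ and all $0\le j\le6r+9$.
\end{LEM}
\begin{proof}
Call the entries of $Y$ by $y_1,\dots,y_4$. The monomials $h=\prod y_k^{e_k}$ with $0\le e_k<q$ are linearly independent functions. For $s+3\le i\le2s$, put
\[
\kappa_i=\Bigl\lfloor2^{-i}\Bigl(8r+\sum_{k=1}^4(e_k\bmod2^i)\Bigr)\Bigr\rfloor .
\]
Let $\mathcal H$ be spanned by the monomials for which some $\kappa_i$ is zero.

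Consider such a monomial $h$. The polynomial $h(Y+xE)x^j$ is a combination of powers $x^m$ with $m=j+\sum e'_k$, where each binary digit of $e'_k$ is at most the corresponding digit of $e_k$. The sum of $x^m$ over $K$ vanishes unless $m=a(q-1)$ for an integer $a\ge1$. In that case $a\le5$, since $j\le q-1$. Hence $j+a\le6r+14\le8r$. As $j+a+\sum e'_k=aq$, the number
\[
j+a+\sum_k(e'_k\bmod2^i)
\]
is a positive multiple of $2^i$ for every $i\le2s$. It is at most $8r+\sum(e_k\bmod2^i)$. So every $\kappa_i$ is positive, a contradiction. Thus $\mathcal H$ has the required vanishing property.

To estimate the dimension, choose $e_1,\dots,e_4$ uniformly at random. Then $1\le\kappa_{s+3}\le4$ and $\kappa_{i+1}=\lfloor(\kappa_i+B_i)/2\rfloor$, where $B_i$ is the sum of the four binary digits in position $i$. So $(\kappa_i)$ is a Markov chain. Its transition probabilities among the states $1,2,3,4$ are given by
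\[
A=\frac1{16}\begin{pmatrix}10&5&0&0\\5&10&1&0\\1&10&5&0\\0&5&10&1\end{pmatrix}.
\]
For $w=(20,22,23,25)^{\mathsf T}$ we have $16Aw=(310,343,355,365)^{\mathsf T}$, so $Aw\le\frac{39}{40}w$. The probability that the chain avoids $0$ is therefore at most $\frac{25}{20}(\frac{39}{40})^{s-3}\le2q^{-1/55}$, where we used $\log_2\frac{40}{39}>\frac2{55}$.
\end{proof}

\begin{THM}\label{gamma}
The biadjacency matrix of $\Gamma$ has rank at most $2q^{-1/55}|\Omega|$ over $\F_2$.
\end{THM}
\begin{proof}
The rank over $\F_2$ equals the rank over $K$. Choose a set $S\subseteq K^{2\times2}$ of size $\dim\mathcal H$ such that restriction to $S$ is a bijection from $\mathcal H$ to $K^S$. For $Y^0\in S$, let $h_{Y^0}\in\mathcal H$ restrict to the indicator of $Y^0$. Let $\Omega_S$ be the set of points whose base lies in $S$.

For $P_0\in\Omega_S$ with base $Y^0$, consider the function
\[
P=(Y,Z_1,\dots,Z_g)\longmapsto h_{Y^0}(Y)\,\varphi_{P_0}(P).
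\]
By Proposition~\ref{extend} and Lemma~\ref{lifted}, it sums to zero on every line. Its restriction to $\Omega_S$ is the indicator of $P_0$. So these functions are linearly independent, and the kernel has dimension at least $|\Omega_S|\ge(1-2q^{-1/55})|\Omega|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
Choose $\Lambda\subseteq K$ of size $d$. Keep the points with $Y_{12}\in\Lambda$ and the lines with direction in $\Lambda$. They induce a $d$-regular subgraph of $\Gamma$ with $m=d|\Omega|/q$ vertices on each side. Since $d\le q<4d$, the result follows from Lemma~\ref{girth} and Theorem~\ref{gamma}.
\end{proof}

We give an application that needs the rank to be a small fraction of $m$. A \emph{network} is an undirected graph with a list of source--sink pairs. Its \emph{routing rate} is the largest $R$ such that a fractional multicommodity flow can send $R$ units between every pair, with total load at most $1$ on each edge. The multiple-unicast conjecture~\cite{LL,HKL} asserts that coding cannot achieve a higher rate than routing. The following corollary contradicts it, using only four rounds of additions modulo $2$. We claim no priority for the failure of the conjecture as such, and it is known~\cite{BGS} that any gap can be amplified to a power of $\log n$. The auxiliary vertex in the proof is modelled on the one in~\cite{AFKL}.

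\begin{COR}\label{coding}
For infinitely many $n$, there is an $n$-vertex network of routing rate $O((\log n)^{-1/60})$ in which a binary linear code delivers one bit from each source to its sink while sending at most one bit along each edge.
\end{COR}
\begin{proof}
Apply Theorem~\ref{explicit} with $d$ large and $g=\lceil d^{56/55}\rceil$. Let $M$ be the biadjacency matrix and $k$ its rank. Label the columns $s_1,\dots,s_m$ and the rows $t_1,\dots,t_m$ so that the edges $s_it_i$ form a perfect matching. Choose a non-singular $k\times k$ submatrix, with row indices $I$ and column indices $J$. For each $i\notin I\cup J$, delete the edge $s_it_i$ and make $(s_i,t_i)$ a source--sink pair with message $x_i$. Add a vertex $o$ adjacent to all $t_i$ with $i\in I$ and all $s_j$ with $j\in J$. Put $x_i=0$ for $i\in I\setminus J$.

First, each $s_j$ with $j\notin J$ sends $x_j$ to its neighbors. Second, each $t_i$ with $i\in I$ sends the sum of the bits it received to $o$. Third, $o$ finds the unique values $x_j$, $j\in J$, for which $Mx$ vanishes on $I$, and sends $x_j$ to $s_j$. Fourth, these vertices $s_j$ forward $x_j$ to their neighbors $t_i$ with $i\notin I$. The rows in $I$ span the row space, so $Mx=0$. Hence the bits received by a sink $t_i$ sum to $x_i$.

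In a flow, at most $k$ units pass through $o$, which has degree $2k$. A path from $s_i$ to $t_i$ avoiding $o$ forms a cycle with the deleted edge, so it has length at least $2g$. Such paths carry at most $dm/(2g)$ units in total. The routing rate is therefore at most
\[
\frac{k+dm/(2g)}{m-2k}=O(d^{-1/55}).
\]
Since $\log n=O(d^{56/55}\log d)$, this is $O((\log n)^{-1/60})$.
\end{proof}

\section{Rank-width of expanders of large girth}

The graphs of Theorem~\ref{explicit} need not be connected. To obtain expansion, we superimpose several randomly relabeled copies, which we can afford because rank is subadditive. The following switching lemma then restores the girth. A \emph{short trail} is a closed walk of positive length at most $g$ with no repeated edge, regarded as a sequence of oriented edges.

\begin{LEM}\label{switch}
Let $d,g\ge3$. Let $G$ be a $d$-regular multigraph on $n\ge d^{8g}$ vertices that is the edge-disjoint union of spanning subgraphs $H_1,\dots,H_k$, each of girth greater than $g$. Suppose that $G$ has at least one and at most $d^{2g}$ short trails. Then we can reduce the number of short trails by interchanging the labels of two vertices in one $H_i$.
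\end{LEM}
\begin{proof}
Take a short trail $C$. It is not contained in a single $H_i$, so at some vertex $v$ it passes from an edge of some $H_i$ to an edge outside $H_i$. Since $gd^{2g}+d^{g+1}<n$, there is a vertex $w$ that lies on no short trail and has distance greater than $g$ from $v$. Let $G'$ be obtained by interchanging $v$ and $w$ in $H_i$.

Form $G^\circ$ from $G$ by splitting $v$ into a vertex $v'$ incident with its edges in $H_i$ and a vertex $v''$ incident with the others, and splitting $w$ into $w'$ and $w''$ in the same way. Then $G'$ arises from $G^\circ$ by identifying $v'$ with $w''$ and $w'$ with $v''$.

Suppose that a short trail of $G'$ is not a closed trail of $G^\circ$. Then it breaks into trails of $G^\circ$ with ends among these four vertices, and one of them has an end at $w'$ or $w''$. In $G$, this piece is a short trail through $w$ or a walk of length at most $g$ between $w$ and $v$. Both are impossible. So every short trail of $G'$ is a short trail of $G^\circ$, and hence of $G$. The trail $C$ is not among them.
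\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
All estimates below hold for sufficiently large $d$, uniformly in $g\ge3$. Let $\varepsilon=\delta/7$, $k=\lceil4/\varepsilon^2\rceil$ and $a=\lfloor d/k\rfloor$. Then $k=\Theta(d^{1/100})$ and $a=\Theta(d^{99/100})$. Write $d=d_1+\dots+d_k$ with each $d_i\in\{a,a+1\}$.

Take the graphs of Theorem~\ref{explicit} of degrees $a$ and $a+1$, and let $n$ be the product of their orders. Then $d^{8g}\le n\le d^{20g}$. Taking disjoint copies, we obtain for each $i$ a $d_i$-regular bipartite graph $H_i$ on $n$ vertices, of girth greater than $g$, whose adjacency matrix has rank at most $8a^{-1/55}n$. However these graphs are placed on a common vertex set, the sum of their adjacency matrices has rank at most
\begin{equation}\label{eq:sum}
8ka^{-1/55}n=O(d^{-1/125})\,n\le\delta n.
\end{equation}
Place them by independent uniformly random bijections, and let $G_0$ be their union as a multigraph.

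Fix disjoint sets $S,T$ of at least $\varepsilon n$ vertices. Each $H_i$ has a perfect matching, whose image is a uniformly random perfect matching. Reveal the partners of the vertices of $S$ one at a time. This takes at least $|S|/2$ steps. Until a partner falls in $T$, each step produces one in $T$ with probability at least $\varepsilon$. So $H_i$ has no edge between $S$ and $T$ with probability at most $e^{-\varepsilon^2n/2}$. The probability that some such pair $S,T$ is not joined in $G_0$ is therefore at most $3^ne^{-2n}<\frac12$.

Next we count short trails. A trail of length $\ell\le g$ is specified by a sequence of $\ell$ vertices and, for each step, the graph $H_i$ containing its edge. The edges assigned to $H_i$ must form a forest. A given forest with $e$ edges and at most $g$ vertices lies in $H_i$ with probability at most $(d_i/(n-g))^e$, as we see by revealing each of its trees outward from a root. So the expected number of short trails is at most
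\[
\sum_{\ell=1}^gn^\ell\Bigl(\frac d{n-g}\Bigr)^\ell\le2(2d)^g\le\tfrac12d^{2g}.
\]
By Markov's inequality, we can fix $G_0$ so that it has at most $d^{2g}$ short trails and every two disjoint sets of at least $\varepsilon n$ vertices are joined.

Apply Lemma~\ref{switch} until no short trail remains. The result is a simple $d$-regular graph $G$ of girth greater than $g$, and \eqref{eq:sum} gives (iii). The interchanges involve at most $2d^{2g}\le\varepsilon n$ vertices, and edges avoiding these vertices are unchanged. So every two disjoint sets of at least $2\varepsilon n$ vertices are joined in $G$, which gives (i). Finally, Lemma~\ref{holes} gives $\tw(G)\ge n-6\varepsilon n-1\ge(1-\delta)n$.
\end{proof}

\section{Rank-width of random graphs}

In this section we prove Theorem~\ref{random}. A sparse random row is unlikely to be a non-zero vector of a given space, unless that space has many vectors of small weight. Here the weight of a vector is the number of its non-zero entries. Given $n$ and $\Delta$, call a subspace \emph{thin} if it has at most $n^{k-1/2}$ vectors of weight $k$ for each $1\le k\le\Delta$. The next lemma is a deterministic variant of the pinning method used in~\cite{CEGHR}.

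\begin{LEM}\label{pin}
Let $M$ be a matrix over $\F_2$ with at most $n$ columns. There is a set $F$ of columns such that the matrix $M'$ obtained by deleting them has a thin row space and
\[
\rank(M)\ge|F|+\rank(M')-\Delta\sqrt n.
\]
\end{LEM}
\begin{proof}
Suppose that the row space has more than $n^{k-1/2}$ vectors of some weight $k\le\Delta$. Then more than $\sqrt n$ of them share the same set $S$ of first $k-1$ non-zero positions. Let $T$ be the set of their last non-zero positions. These $|T|$ vectors are linearly independent and supported in $S\cup T$. So deleting the columns in $S\cup T$ lowers the rank by at least $|T|\ge|S\cup T|-\Delta$. Repeat this until the row space is thin. Each step deletes more than $\sqrt n$ columns, so there are at most $\sqrt n$ steps.
\end{proof}

\begin{PROP}\label{uniform}
Let $\varepsilon,C>0$ and let $n$ be sufficiently large. For every $p\le\frac12$, with probability at least $1-e^{-Cn}$, all disjoint vertex sets $V_1,V_2$ of $G(n,p)$ satisfy
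\[
\rho(V_1,V_2)\ge\nu(V_1,V_2)-\varepsilon n.
\]
\end{PROP}
\begin{proof}
Let $c=(C+2)/\varepsilon^2$, and suppose first that $p\ge c/n$. Fix $V_1,V_2$ and reveal the rows of $N_{V_1,V_2}$ in order. By~\cite[Proposition 3.1]{LLO}, a random row lies in a given subspace of codimension $j$ with probability at most $(1-p)^j$. If the inequality fails, then the rank is less than $\min(|V_1|,|V_2|)-\varepsilon n$. So more than $\varepsilon n$ rows lie in the span of the earlier rows, and this span always has codimension greater than $\varepsilon n$. Summing over $V_1,V_2$ and the set of these rows, we bound the probability of failure by $3^n2^ne^{-c\varepsilon^2n}\le e^{-Cn}$.

Now let $p<c/n$. Call a pair of disjoint sets $U_1,U_2$ \emph{degenerate} if $N_{U_1,U_2}$ has no zero row, has a thin row space, and has rank at most $|U_1|-\varepsilon n/2$. Fix a pair and reveal the rows in order. Call a row \emph{bad} if the span of the earlier rows is thin and contains it as a non-zero vector. Conditional on the earlier rows, a row is bad with probability at most
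\[
\sum_{k=1}^\Delta n^{k-1/2}p^k+\binom n{\Delta+1}p^{\Delta+1}
\le\frac1{\sqrt n}\sum_{k=1}^\Delta c^k+\frac{c^{\Delta+1}}{(\Delta+1)!}=:\alpha .
\]
Choose $\Delta$, and then $n$, so large that $6\alpha^{\varepsilon/2}\le e^{-C}$. Subspaces of thin spaces are thin, so a degenerate pair has at least $\varepsilon n/2$ bad rows. Hence a degenerate pair exists with probability at most $3^n2^n\alpha^{\varepsilon n/2}\le e^{-Cn}$.

Suppose that there is none, and take any disjoint $V_1,V_2$. Apply Lemma~\ref{pin} to $N_{V_1,V_2}$ to get $F\subseteq V_2$. Let $U_2=V_2\setminus F$, and let $U_1$ be the set of vertices of $V_1$ with a neighbor in $U_2$. Since this pair is not degenerate,
\[
\rho(V_1,V_2)\ge|F|+|U_1|-\frac{\varepsilon n}2-\Delta\sqrt n.
\]
The set $F\cup U_1$ meets every edge between $V_1$ and $V_2$, so $|F|+|U_1|\ge\nu(V_1,V_2)$. The result follows for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{random}]
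For $G(n,p)$, part (i) follows from Proposition~\ref{uniform}. For fixed $d$ and even $dn$, there are $n^{dn/2}e^{O(n)}$ labeled $d$-regular graphs on $n$ vertices~\cite{BC}. So $G(n,d/n)$ is $d$-regular with probability at least $e^{-C'n}$ for some $C'=C'(d)$, and conditional on this event it is uniformly distributed. Proposition~\ref{uniform} with $C=C'+1$ now gives (i) in the regular case. Part (ii) follows from (i) and \eqref{eq:widths}.

By Friedman's theorem~\cite{Fri}, a.a.s.\ all eigenvalues of the random $d$-regular graph other than the largest have absolute value at most $2\sqrt{d-1}+o(1)$. By the expander mixing lemma, every two disjoint sets of at least $2n/\sqrt d$ vertices are then joined by an edge. Lemma~\ref{holes} gives $\tw(G)+1>n-6n/\sqrt d$, and (iii) follows from (ii).
\end{proof}

\end{document}
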